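\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm, amsmath, amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}

\title{Large unavoidable sets in Euclidean Ramsey theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer and Straus asked whether, in each fixed dimension, every sufficiently large finite set can be avoided by some red/blue-colouring. We show that for measurable colourings the answer is no. More precisely, there is a single dimension $n$ and there are arbitrarily large finite sets $X \subset \mathbb{E}^n$ such that every measurable subset of $\mathbb{E}^n$ of upper density at least $2/5$ contains a congruent copy of $X$.
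\end{abstract}

\maketitle

\section{Introduction}

Write $\EE^n$ for $\RR^n$ with its usual metric and call a set a \emph{copy} of $X$ if it is isometric to $X$. The notation $\EE^n \rightarrow (X_1, X_2)$ records that, however the points of $\EE^n$ are coloured red and blue, some copy of $X_1$ is entirely red or some copy of $X_2$ is entirely blue.

Such relations were first studied systematically by Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer and Straus~\cite{EGMRSS1, EGMRSS2}. When $X$ is fixed and the dimension may grow, a good deal is now known. Conlon and Wu~\cite{CW} showed that a red three-term unit progression and a long blue one can be avoided together in every dimension, Conlon and F\"uhrer~\cite{CFu} extended this to all non-spherical red sets and the sets that cannot be avoided with any number of colours have recently been classified~\cite{OAI1}. We are interested in the opposite regime, where the dimension is fixed and $X$ grows. The basic question here is due to Erd\H{o}s et al.~\cite{EGMRSS2} and is highlighted in~\cite{CW}: given $n$, is there an $m$ such that $\EE^n \nrightarrow (X,X)$ for all $m$-point sets $X \subset \EE^n$?

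The existing evidence points towards a positive answer. On the line, this follows from the local lemma of Erd\H{o}s and Lov\'asz~\cite{EL}. In general, a theorem of Conlon and Fox~\cite{CF19}, sharpened by Currier, Mody, Xie and Zhang~\cite{CMXZ}, implies that $\EE^n \nrightarrow (X,X)$ whenever $X$ has minimum distance one, diameter at most $R-1$ and at least $10^{4n} \log_2 R$ points. The colourings in~\cite{CF19, CMXZ}, like the spherical colourings in~\cite{EGMRSS1, CW}, are Lebesgue measurable. We show that for measurable colourings the answer is negative.

\begin{theorem} \label{thm:col}
There is a natural number $n$ such that, for every $m$, there is a set $X \subset \EE^n$ with $|X| = m$ which has a monochromatic copy in every measurable red/blue-colouring of $\EE^n$.
\end{theorem}

The sets we use are simple to describe and the copy may always be found in the larger colour class. The \emph{upper density} of a measurable set $A \subset \EE^n$ is $\limsup_{R \to \infty} |A \cap [-R,R]^n|/(2R)^n$. One of the two classes in a measurable colouring has upper density at least $1/2$, so Theorem~\ref{thm:col} is a consequence of the following result.

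\begin{theorem} \label{thm:main}
There is an absolute constant $n_0$ such that the following holds for all $n \geq n_0$ and all $m$. Let $\theta_1, \dots, \theta_m \in \RR^n$ be unit vectors, any $n$ or fewer of which are linearly independent. If $\epsilon > 0$ is sufficiently small in terms of these vectors, then every measurable set $A \subset \EE^n$ of upper density at least $2/5$ contains a copy of
\[X = \{\epsilon^{4^v} \theta_v : 1 \leq v \leq m\}.\]
\end{theorem}

We do not settle the question for non-measurable colourings. For these, applying Theorem~\ref{thm:main} to the closure of a colour class only gives monochromatic sets arbitrarily close to a copy of $X$.

The point of Theorem~\ref{thm:main} is that neither the dimension nor the density depends on $m$ and that the scale of $X$ does not depend on $A$. We know of no earlier result with these features. Density theorems in the style of Bourgain~\cite{B86} produce dilates of $X$ that are large in terms of $A$. Averaging over translations gives a copy of any $m$-point set once the density exceeds $1 - 1/m$, and results of Falconer, Kova\v{c} and Yavicoli~\cite{FKY} and Kova\v{c} and Santos Sep\v{c}i\'c~\cite{KS} show that, for the worst $m$-point sets, the required density does tend to $1$.

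To prove the theorem, we reveal a random copy of $X$ by a sequence of smaller and smaller rotations. For each point, the conditional probability that it lands in $A$ is a martingale. Because the $\theta_v$ are in general position, any $n-1$ of these martingales take almost independent steps. Because the differences between the exponents $4^v$ are distinct, two of them rarely move at the same time. We will show that these two properties allow all $m$ martingales to be steered away from zero.

\section{Preliminaries}

This section collects the lemmas we need. We write $\Pb$ and $\Ex$ for probability and expectation. Implied constants in the notation $O(\cdot)$ and $\ll$ may depend on $n$ and on the vectors $\theta_v$, while \emph{absolute} constants depend on nothing.

\subsection{Martingales with limited independence}

For $a, b \in [0,1]$, let $d(a,b) = (\sqrt{a} - \sqrt{b})^2$. This function is continuous, jointly convex and at most $|a-b|$.

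\begin{lemma} \label{lem:energy}
If $(M_j)$ is a $[0,1]$-valued martingale and $D_j = d(M_j, M_{j+1})$, then $\Ex \sum_j D_j \leq 2$ and $\Ex (\sum_j D_j)^2 \leq 10$.
\end{lemma}

\begin{proof}
Writing $(\cF_j)$ for the filtration, we have
\[\Ex[D_j \mid \cF_j] = 2\sqrt{M_j}\Big(\sqrt{M_j} - \Ex\big[\sqrt{M_{j+1}} \mid \cF_j\big]\Big) \leq 2\Big(\sqrt{M_j} - \Ex\big[\sqrt{M_{j+1}} \mid \cF_j\big]\Big).\]
Telescoping gives $\Ex[\sum_{s \geq j} D_s \mid \cF_j] \leq 2$ for every $j$. Hence, $\Ex(\sum_j D_j)^2 = \sum_j \Ex[D_j(D_j + 2\sum_{s>j} D_s)] \leq 5 \sum_j \Ex D_j \leq 10$.
\end{proof}

The next lemma is the heart of the argument. Random variables are \emph{$K$-wise independent} if any $K$ or fewer of them are independent. The weight used in the proof is the square of a truncated expansion, a device familiar from Selberg's sieve.

\begin{lemma} \label{lem:step}
For every $T \geq 1$, there is $K \geq 2$ such that the following holds for all $m$. Let $\xi_1, \dots, \xi_m$ be $K$-wise independent. For each $v$, let $\varphi_v \geq 0$ satisfy $\Ex \varphi_v(\xi_v)^2 = 1$, let $\delta_v$ be the variance of $\varphi_v(\xi_v)$ and let $\nu_v$ be the law of $\xi_v$ reweighted by $\varphi_v^2$. Suppose that $h_{vw} \geq 0$, for $v < w$, are measurable functions with
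\[\sum_{v<w} \delta_v \delta_w + \sum_{v<w} \iint h_{vw} \, d\nu_v \, d\nu_w < T.\]
Then, with positive probability, $\varphi_v(\xi_v) > 0$ for all $v$ and $\sum_{v<w} h_{vw}(\xi_v, \xi_w) < T$.
\end{lemma}

\begin{proof}
Choose $k \geq 3$ with $5T(1+2T)^2 (2T)^{k-3} \leq (k-3)!$ and set $K = 2k+2$. Call the two sums in the hypothesis $\Delta$ and $I$ and suppose that the conclusion fails.

We first truncate the $h_{vw}$. With the convention $h_{wv}(z',z) = h_{vw}(z,z')$, let $\sigma_v(z) = \sum_{w \neq v} \int h_{vw}(z, \cdot) \, d\nu_w$ and let $Z_v$ be the set where $\varphi_v = 0$ or $\sigma_v > 2T$. Put
\[g_v = T 1_{Z_v}, \qquad g_{vw} = \min(h_{vw}, T) 1_{Z_v^c \times Z_w^c}, \qquad H = \sum_v g_v(\xi_v) + \sum_{v<w} g_{vw}(\xi_v, \xi_w).\]
By assumption, $H \geq T$ almost surely. The part of $I$ coming from outside the sets $Z_v^c \times Z_w^c$ is at least $\frac12 \sum_v \int_{Z_v} \sigma_v \, d\nu_v \geq T \sum_v \nu_v(Z_v)$, so
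\begin{equation} \label{eq:trunc}
\sum_v \int g_v \, d\nu_v + \sum_{v<w} \iint g_{vw} \, d\nu_v \, d\nu_w \leq I.
\end{equation}

Write $\varphi_v = c_v + \psi_v$ with $c_v = \Ex \varphi_v$, so that $\Ex \psi_v^2 = \delta_v$ and $c_v^2 = 1 - \delta_v$, and let
\[W = \sum_{|S| \leq k} \prod_{v \in S} \psi_v \prod_{v \notin S} c_v.\]
Each term of $W^2$ and $W^2 H$ involves at most $K$ of the variables, so we may compute their expectations as if the $\xi_v$ were fully independent. Let $\cS$ be a random set containing each $v$ independently with probability $\delta_v$ and let $p = \Pb(|\cS| \geq k-1)$. By orthogonality, $\Ex W^2 = \Pb(|\cS| \leq k) \geq 1 - p$.

Given $v < w$, group the terms of $W$ according to $S' = S \setminus \{v,w\}$. The factor depending on $v$ and $w$ is $\varphi_v \varphi_w$ if $|S'| \leq k-2$, is $\varphi_v \varphi_w - \psi_v \psi_w$ if $|S'| = k-1$ and is $c_v c_w$ if $|S'| = k$. Its square is always at most $4(\varphi_v^2 + \psi_v^2)(\varphi_w^2 + \psi_w^2)$. The remaining factors are orthogonal, with squared norms $\Pb(\cS \setminus \{v,w\} = S')$. Therefore,
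\[\Ex[W^2 g_{vw}] \leq \iint g_{vw} \, d\nu_v \, d\nu_w + 4p \, \Ex[(\varphi_v^2 + \psi_v^2)(\varphi_w^2 + \psi_w^2) g_{vw}].\]
In the same way, $\Ex[W^2 g_v] \leq \int g_v \, d\nu_v + 4p \, \Ex[(\varphi_v^2 + \psi_v^2) g_v]$. Add these inequalities and expand the coefficient of $4p$. The terms with no $\psi$ contribute at most $T$, by~\eqref{eq:trunc}. Those in which only $\psi_v$ appears contribute at most $2T\delta_v$, since $g_v + \sum_{w \neq v} \int g_{vw} \, d\nu_w \leq 2T$ pointwise. The term containing $\psi_v$ and $\psi_w$ contributes at most $T \delta_v \delta_w$. With $\Lambda = \sum_v \delta_v$, we obtain
\[T(1-p) \leq \Ex[W^2 H] \leq I + 4pT(1+\Lambda)^2.\]
Since $\Lambda^2 \leq \Lambda + 2\Delta \leq \Lambda + 2T$, we have $\Lambda \leq 2T$. A union bound gives $p \leq \Delta \Lambda^{k-3}/(k-3)!$. By the choice of $k$, it follows that $T \leq I + 5pT(1+\Lambda)^2 \leq I + \Delta$, a contradiction.
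\end{proof}

We iterate this lemma with a potential function, in the spirit of Erd\H{o}s and Selfridge~\cite{ES}. Given $[0,1]$-valued martingales $M^1, \dots, M^m$ with respect to a filtration $\cF_0 \subset \dots \subset \cF_J$, set
\[D^v_s = d(M^v_s, M^v_{s+1}), \qquad a^v_{j,s} = \Ex[D^v_s \mid \cF_j] \quad (j \leq s < J).\]
We call $Y^v_j = (M^v_j, a^v_{j,j}, \dots, a^v_{j,J-1})$ the \emph{state} of $M^v$ at time $j$.

\begin{lemma} \label{lem:steer}
For all $0 < c < 1 \leq C$, there is $K = K(c,C)$ such that the following holds for all $m$ and $J$. Suppose that
\begin{enumerate}
\item[(i)] for each $j < J$, the states $Y^1_{j+1}, \dots, Y^m_{j+1}$ are $K$-wise independent conditional on $\cF_j$;
\item[(ii)] $\Pb(\min_v M^v_0 \geq c) \geq c$;
\item[(iii)] $\sum_{v<w} \sum_s \Ex[D^v_s D^w_s] \leq C$.
\end{enumerate}
Then $\Pb(\min_v M^v_J > 0) > 0$.
\end{lemma}

\begin{proof}
Take $K$ from Lemma~\ref{lem:step} with $T = 2C/c^3$. Call time $j$ \emph{safe} if every $M^v_j$ is positive and
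\[\Phi_j = \sum_{v<w} \sum_{s \geq j} \frac{a^v_{j,s} a^w_{j,s}}{M^v_j M^w_j} < T.\]
Repeated use of pairwise conditional independence gives $\Ex[a^v_{0,s} a^w_{0,s}] = \Ex[a^v_{s,s} a^w_{s,s}] = \Ex[D^v_s D^w_s]$. Hence, by (ii), (iii) and Markov's inequality, time $0$ is safe with probability at least $c/2$.

Now condition on $\cF_j$ and suppose that time $j$ is safe. We apply Lemma~\ref{lem:step} with
\[\xi_v = Y^v_{j+1}, \qquad \varphi_v = \sqrt{M^v_{j+1}/M^v_j}, \qquad h_{vw} = \sum_{s > j} \frac{a^v_{j+1,s} a^w_{j+1,s}}{M^v_{j+1} M^w_{j+1}},\]
taking $h_{vw} = 0$ if the denominator vanishes. Here $\delta_v \leq \Ex[(\varphi_v - 1)^2 \mid \cF_j] = a^v_{j,j}/M^v_j$ and
\[\iint h_{vw} \, d\nu_v \, d\nu_w \leq \sum_{s>j} \frac{a^v_{j,s} a^w_{j,s}}{M^v_j M^w_j}.\]
The sum in the hypothesis of that lemma is therefore at most $\Phi_j < T$, so time $j+1$ is safe with positive conditional probability. By induction, time $J$ is safe with positive probability.
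\end{proof}

\subsection{Small random rotations}

From now on, $n \geq 5$. Functions on $S^{n-1}$ are real-valued, norms are taken with respect to normalised surface measure and $h = \sum_{l \geq 0} h_l$ is the expansion of $h$ into spherical harmonics. If $U$ is Haar distributed in $SO(n)$, then
\begin{equation} \label{eq:geg}
\Ex[h(U\omega) h'(U\omega')] = \sum_l \langle h_l, h'_l \rangle G_l(\omega \cdot \omega'),
\end{equation}
where $G_l$ is the Gegenbauer polynomial normalised by $G_l(1) = 1$. We use the following standard estimates (see~\cite[Chapter VII]{Sz}): $|G_l| \leq 1$ on $[-1,1]$, $G_l(t) \to 0$ as $l \to \infty$ for each fixed $|t| < 1$ and, for $|\omega - \omega'| \leq 1$,
\[1 - G_l(\omega \cdot \omega') \ll (l|\omega - \omega'|)^2, \qquad |G_l(\omega \cdot \omega')| \ll (l|\omega - \omega'|)^{-1/2}.\]

Fix a bi-invariant Riemannian metric on $SO(n)$. For small $\rho > 0$, a \emph{$\rho$-rotation} is a uniformly random element $B$ of the ball of radius $\rho$ about the identity. Its law is invariant under conjugation. Moreover, as one sees in exponential coordinates, $|B\omega - \omega| \ll \rho$ and $\Pb(|B\omega - \omega'| \leq t\rho) \ll t$ for all unit vectors $\omega, \omega'$ and, if $R$ is within distance $t\rho$ of the identity, the laws of $B$ and $BR$ differ by $O(t)$ in total variation.

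Let $Q_\rho h(\omega) = \Ex h(B\omega)$. By conjugation invariance, $Q_\rho h(U\theta) = \Ex_B h(UB\theta)$ for all $U$ and $\theta$. The operator $Q_\rho$ multiplies $h_l$ by $\kappa_\rho(l) = \Ex G_l(\omega \cdot B\omega)$, where
\begin{equation} \label{eq:kappa}
|\kappa_\rho(l)| \leq 1, \qquad 1 - \kappa_\rho(l) \ll (l\rho)^2, \qquad |\kappa_\rho(l)| \ll (l\rho)^{-1/2}.
\end{equation}
The next lemma says that a small rotation of random size moves a few points almost independently.

\begin{lemma} \label{lem:indep}
Let $\theta_1, \dots, \theta_k$ be linearly independent unit vectors with $k < n$ and let $h^1, \dots, h^k : S^{n-1} \to [-1,1]$ be measurable. Let $\tau$ be uniform in a subinterval of $[L/3, \infty)$ of length $L/3$, let $B$ be a $\rho$-rotation with $\rho = e^{-\tau}$ and let $U$ be an independent Haar distributed rotation. Then
\[\Ex_{\tau, U} \Big| \Ex_B \prod_v h^v(UB\theta_v) - \prod_v Q_\rho h^v(U\theta_v) \Big| \to 0\]
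as $L \to \infty$, uniformly in the functions and the interval.
\end{lemma}

\begin{proof}
Replace the factors one at a time. It suffices to bound, for each $v$, the mean absolute value of $\Ex_B[H \cdot (h^v(UB\theta_v) - Q_\rho h^v(U\theta_v))]$, where $|H| \leq 1$ and $H$ depends on $B$ only through the $B\theta_w$ with $w \neq v$. Choose a two-dimensional subspace which is orthogonal to these $\theta_w$ but not to $\theta_v$ and let $R$ be a rotation of this subspace through an angle chosen uniformly from $[0, \rho/L]$. Replacing $B$ by $BR$ leaves $H$ unchanged and costs $O(1/L)$. It is therefore enough to show that
\[\Ex_{U,B} \big|\Ex_R h^v(UBR\theta_v) - Q_\rho h^v(U\theta_v)\big|^2 = \sum_l \|h^v_l\|_2^2 \, q_l\]
is small on average over $\tau$. By~\eqref{eq:geg}, with $R'$ an independent copy of $R$,
\[q_l = \Ex G_l(R\theta_v \cdot R'\theta_v) - 2\kappa_\rho(l) \Ex G_l(BR\theta_v \cdot \theta_v) + \kappa_\rho(l)^2.\]
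The estimates above give $q_l \ll \min\{(l\rho)^2, 1, (l\rho/L)^{-1/2}\}$. The mean of this over $\tau$ is $O(\log L/L)$, uniformly in $l$.
\end{proof}

\begin{lemma} \label{lem:pair}
For all linearly independent unit vectors $\theta, \theta'$ and all $\zeta > 0$, there is $C'$ such that, if $h, h' : S^{n-1} \to [0,1]$ have means $\mu, \mu'$, then $\Ex[h(U\theta) h'(U\theta')] \leq C' \mu\mu' + \zeta(\mu + \mu')/2$.
\end{lemma}

\begin{proof}
Choose $l_0$ with $|G_l(\theta \cdot \theta')| \leq \zeta$ for $l > l_0$. Projection onto the harmonics of a fixed degree has a bounded kernel, so the terms of~\eqref{eq:geg} with $l \leq l_0$ contribute at most $C'\mu\mu'$ for some $C'$. The others contribute at most $\zeta \|h\|_2 \|h'\|_2 \leq \zeta \sqrt{\mu\mu'}$.
\end{proof}

\subsection{Averages on a torus}

Let $\TT$ be a torus $\RR^n/(2R\ZZ)^n$, with normalised measure and characters $e^{i\xi \cdot x}$. None of our estimates will depend on $R$. Write $P_t$ for convolution with the Gaussian of standard deviation $e^{-t}$ in each coordinate and $S_r$ for averaging over the sphere of radius $r$. The Fourier multiplier of $S_r$ is $\Omega_n(r|\xi|)$, where $\Omega_n(t)$ is the mean of $\cos(t\omega_1)$ over $\omega \in S^{n-1}$. Recall that $|\Omega_n(t)| \ll t^{-1/2}$. Also, $\inf_t \Omega_n(t) \to 0$ as $n \to \infty$, because the density of $\sqrt{n}\omega_1$ converges in $L^1$ to the Gaussian density.

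The proof of the following lemma uses Rota's dilation trick~\cite{Rota}.

\begin{lemma} \label{lem:rota}
If $f : \TT \to [0,1]$ and $t_0 < t_1 < \cdots$, then $\|\sum_k d(P_{t_k} f, P_{t_{k+1}} f)\|_2^2 \leq 10$.
\end{lemma}

\begin{proof}
Let $(W_s)$ be Brownian motion on $\TT$ with $W_0$ uniform and let $N_k$ be the conditional expectation of $f(W_0)$ given the $W_s$ with $s \geq e^{-2t_k}/2$. Then $(N_k)$ is a martingale and, by reversibility, $\Ex[N_k \mid W_0] = P_{t_k} f(W_0)$. Since $d$ is jointly convex, the sum in the statement, evaluated at $W_0$, is at most $\Ex[\sum_k d(N_k, N_{k+1}) \mid W_0]$. Now apply Lemma~\ref{lem:energy}.
\end{proof}

Our last lemma is where the exponents $4^v$ are used. It is proved by comparison with a sequence of Riesz products.

\begin{lemma} \label{lem:riesz}
There is an absolute constant $C_0$ such that, for all $r_1 > \dots > r_m > 0$ and all non-negative functions $e_0, e_1, \dots$ on $\TT$,
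\[\sum_{1 \leq v < w \leq m} \sum_{k \geq 0} \langle e_{k + 4^v}, S_{r_v} e_{k + 4^w} \rangle \leq C_0 \Big\| \sum_i e_i \Big\|_2^2.\]
\end{lemma}

\begin{proof}
We may assume that only finitely many $e_i$ are non-zero. We begin by dominating $S_r$ by an operator with a monotone multiplier. Since $\Omega_5(t) = 3(\sin t - t\cos t)/t^3$, there is an absolute constant $b$ with $|\Omega_5'(t)| \leq bt(1+t^2)^{-3/2}$. Hence, $\Psi(t) = \Omega_5(t) + b(1+t^2)^{-1/2}$ decreases from $1+b$ to $0$. Let $W_r$ be the operator with multiplier $\Ex \Psi(r|\xi_V|)$, where $\xi_V$ is the projection of $\xi$ onto a uniformly random five-dimensional subspace $V$. We have $\Ex \Omega_5(r|\xi_V|) = \Omega_n(r|\xi|)$ and $(1+t^2)^{-1/2}$ is a mixture of Gaussians, so $W_r - S_r$ is convolution with a positive measure. Writing $m_v(\xi)$ for the multiplier of $W_{r_v}$, we have $0 \leq m_1(\xi) \leq \dots \leq m_m(\xi) \leq 1+b$.

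Let $\phi(t) = (2 + \cos t)/3$ and, for $s \in \ZZ$, let $p_v(s) = \prod_{j=v}^m \phi(\pi s/4^j)$, so that $p_{m+1} = 1$. These functions are positive definite on $\ZZ$ and $0 \leq p_v \leq p_{v+1}$. Suppose that $s = 4^w - 4^v$ with $v < w \leq m$. The factor with $j = v$ equals $1/3$ and that with $j = w$ is at least $1/3$. Mod $2\pi$, the angle $\pi s/4^j$ has size at most $\pi 4^{v-j}$ for $v < j < w$ and at most $\pi 4^{w-j}$ for $j > w$. Since $\phi(t) \geq 1 - t^2/6$, these remaining factors have product at least $3/4$. Therefore, $p_{v+1}(s) - p_v(s) \geq 1/6$.

It follows that the sum we wish to bound is at most
\[6 \sum_{v=1}^m \sum_{i, i'} (p_{v+1} - p_v)(i' - i) \langle e_i, W_{r_v} e_{i'} \rangle = 6 \sum_\xi \sum_{v=1}^m m_v(\xi) \big(q_{v+1}(\xi) - q_v(\xi)\big),\]
where $q_v(\xi) = \sum_{i,i'} p_v(i'-i) \widehat{e_i}(\xi) \overline{\widehat{e_{i'}}(\xi)} \geq 0$. Summing by parts, the inner sum is at most $(1+b) q_{m+1}(\xi)$. Since $\sum_\xi q_{m+1}(\xi) = \|\sum_i e_i\|_2^2$, we may take $C_0 = 6(1+b)$.
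\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Let $c = 1/500$ and $C = 40C_0 + 2$ and let $K = K(c,C)$ be given by Lemma~\ref{lem:steer}. Choose $n_0 > \max(K,4)$ so that $\Omega_n \geq -1/100$ for all $n \geq n_0$. Note that $n_0$ is an absolute constant.

Fix $n \geq n_0$ and $\theta_1, \dots, \theta_m$. Write $\epsilon = e^{-L}$ and $r_v = e^{-4^v L}$ and suppose that, for a sequence of values of $L$ tending to infinity, some set $A$ of upper density at least $2/5$ contains no copy of $X$. All $o(1)$ terms refer to this sequence. Choose $R$ and a Borel subset of $A \cap [-R+1, R-1]^n$ of measure at least $0.399(2R)^n$ and extend this subset periodically with period $2R$. Since $X$ has diameter less than $2$, this creates no copies of $X$. We therefore have a Borel function $f : \TT \to \{0,1\}$ with $\int f \geq 0.399$ such that
\begin{equation} \label{eq:nocopy}
\min_v f(x + r_v U\theta_v) = 0 \quad \text{for all } x \in \TT \text{ and } U \in SO(n).
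\end{equation}
We will build martingales which end at these values and satisfy the hypotheses of Lemma~\ref{lem:steer} in the limit as $L \to \infty$.

\subsection{The martingales}

Let $C'$ be a constant for which Lemma~\ref{lem:pair} holds with $\zeta = m^{-2}$ for all pairs $\theta_v, \theta_w$. Fix $\eta > 0$ with $C'\sqrt{\eta} \leq m^{-2}$ and set $J = \lceil 3m/\eta \rceil + 1$. These numbers do not depend on $L$.

For $x \in \TT$, define $F^v_x(\omega) = f(x + r_v\omega)$ on $S^{n-1}$ and, for $k \geq 0$, let
\[\sigma_k(x) = \sum_v \ \sum_{e^{kL} \leq l < e^{(k+1)L}} \|(F^v_x)_l\|_2^2,\]
so that $\sum_k \sigma_k(x) \leq m$. Mark $k$ if adding $\sigma_k(x)$ to $\sum_{i<k} \sigma_i(x)$ takes this sum to or past a new multiple of $\eta$. There are at most $m/\eta$ marked integers and any run of unmarked integers has total weight at most $\eta$. Select $0$, the marked integers and their non-negative neighbours and then add the smallest unselected integers until there are exactly $J$. Call these $0 = k_0 < k_1 < \dots < k_{J-1}$ and put $k_J = \infty$. They are measurable functions of $x$. We call a step $s \in \{0, \dots, J-1\}$ \emph{short} if $k_{s+1} = k_s + 1$ and \emph{light} otherwise. By construction,
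\begin{equation} \label{eq:light}
\sum_{k_s \leq k \leq k_{s+1}} \sigma_k(x) \leq \eta \quad \text{for every light step } s.
\end{equation}

Now let $x$ be uniform in $\TT$, let $u = (u_0, u_1, \dots)$ be a sequence of uniform elements of $[1/3, 2/3]$ and let $U_0$ be Haar distributed, with all these choices independent. For $0 \leq j < J$, set
\[\tau_j = (k_j + u_{k_j})L, \qquad \rho_j = e^{-\tau_j}, \qquad U_{j+1} = U_j B_j,\]
where $B_j$ is a fresh $\rho_j$-rotation. Each $U_j$ is Haar distributed and independent of $(x,u)$. Given $x$, the $\tau_j$ are independent and uniform in intervals of length $L/3$. (Choosing scales at which a function has little energy is a standard device in this area, going back at least to~\cite{B86}.)

Write $U = U_J$ and $y_v = x + r_v U\theta_v$. Let $\cF_j$ be generated by $x, u, U_0, \dots, U_j$ and define
\[M^v_j = \Ex[f(y_v) \mid \cF_j] = Q_{\rho_j} \cdots Q_{\rho_{J-1}} F^v_x(U_j\theta_v).\]
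The operator on the right multiplies harmonics of degree $l$ by $\bar\kappa_j(l) = \prod_{j \leq i < J} \kappa_{\rho_i}(l)$. By~\eqref{eq:kappa}, for $j < J$,
\begin{equation} \label{eq:kbar}
1 - \bar\kappa_j(l) \ll (l\rho_j)^2, \qquad |\bar\kappa_j(l)| \ll (l\rho_j)^{-1/2}.
\end{equation}

We first show that $M^v_j$ is close to a local average of $f$ at the final position $y_v$. Let $H^v_j = P_{4^v L + \tau_j} f(y_v)$ for $j < J$ and let $H^v_J = f(y_v) = M^v_J$.

\begin{claim} \label{cl:approx}
$\Ex|M^v_j - H^v_j|^2 = o(1)$ for all $v$ and $j$.
\end{claim}

\begin{proof}
Let $j < J$, put $\lambda(t) = \min(t, t^{-1/2})$ and note that $\int_0^\infty \lambda(t) \, dt/t < \infty$. We compare both variables with $N = Q_{\rho_j} F^v_x(U\theta_v)$. Writing $\kappa = \kappa_{\rho_j}(l)$ and $\bar\kappa = \bar\kappa_j(l)$, we have
\[\Ex[(M^v_j - N)^2 \mid x, u] = \sum_l \|(F^v_x)_l\|_2^2 \, (\bar\kappa^2 + \kappa^2 - 2\kappa\bar\kappa^2) \ll \sum_l \|(F^v_x)_l\|_2^2 \, \lambda(l\rho_j),\]
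by~\eqref{eq:kappa} and~\eqref{eq:kbar}. Averaging over $\tau_j$ for fixed $x$ gives $O(1/L)$.

For $\tau \geq L/3$ and $\rho = e^{-\tau}$, let $I(x,\tau)$ be the mean over $\omega \in S^{n-1}$ of $|Q_\rho F^v_x(\omega) - P_{4^v L + \tau} f(x + r_v\omega)|^2$. By Parseval's identity in $x$,
\[\int_\TT I(x,\tau) \, dx = \sum_\xi |\widehat f(\xi)|^2 \, \Ex_\omega \big| \Ex_B e^{i r_v \xi \cdot B\omega} - e^{i r_v \xi \cdot \omega} e^{-t^2/2} \big|^2,\]
where $t = r_v \rho |\xi|$ and $B$ is a $\rho$-rotation. The expectation is $O(t^2)$ for $t \leq 1$. For $t \geq 1$, it is $O(t^{-1/2})$, since, for an independent copy $B'$ of $B$ and any unit vector $\theta$,
\[\Ex_\omega |\Ex_B e^{i r_v \xi \cdot B\omega}|^2 = \Ex \, \Omega_n(r_v |\xi| |B\theta - B'\theta|) \ll t^{-1/2}.\]
It is thus always $O(\lambda(t))$, so $\int_\TT \int_{L/3}^\infty I(x,\tau) \, d\tau \, dx \ll 1$. Given $x$, the variable $\tau_j$ has density at most $3/L$. Hence, $\Ex|N - H^v_j|^2 = \Ex I(x,\tau_j) \ll 1/L$.
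\end{proof}

\subsection{The starting position}

The next claim is the only place where the density of $A$ is used.

\begin{claim} \label{cl:start}
$\Pb(\min_v H^v_0 \geq c) \geq c$ for $L$ sufficiently large.
\end{claim}

\begin{proof}
Note that $\tau_0 = u_0 L$ is independent of $(x,U)$. Let $g_v = P_{4^v L + \tau_0} f$, so that $H^v_0 = g_v(y_v)$ and $g_v$ has Lipschitz constant $O(1/s_v)$, where $s_v = r_v \rho_0$. Let $\Gamma \subset \TT$ be the set on which $\min_v g_v \geq 3c$ and let $\gamma$ be its measure.

For $a > 0$, let $\chi_a$ be $0$ below $a$, $1$ above $a + c$ and linear in between and put
\[\beta^a_v = (1 - \chi_a(g_v)) \prod_{w<v} \chi_a(g_w).\]
These functions are non-negative, $\beta^a_v$ vanishes where $g_v \geq a + c$ and $\sum_v \beta^a_v = 1 - \prod_v \chi_a(g_v)$. Moreover, $\beta^a_v$ has Lipschitz constant $O(1/s_v)$, so its part with frequencies $|\xi| > \Xi$ has $L^2$-norm $O(1/(s_v\Xi))$.

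We first show that $\gamma$ is large. Since $\prod_v \chi_{3c}(g_v) \leq 1_\Gamma$,
\[\int f \leq \gamma + \sum_v \langle f, \beta^{3c}_v \rangle \leq \gamma + 4c + \sum_v \langle f - g_v, \beta^{3c}_v \rangle.\]
Frequencies $|\xi| > L/s_v$ contribute $O(1/L)$ to the $v$th inner product in the last sum. The part of $f - g_v$ with $|\xi| \leq L/s_v$ has squared norm
\[\sum_{s_v|\xi| \leq L} |\widehat f(\xi)|^2 \big(1 - e^{-s_v^2|\xi|^2/2}\big)^2,\]
whose mean over $u_0$ is $O(\log L/L)$. As $0.399 - 4c = 0.391$, it follows that $\gamma \geq 0.39$ with probability $1 - o(1)$. Fix a value of $u_0$ for which this holds and write $\beta_v = \beta^c_v$.

Suppose that $x \in \Gamma$ and $g_v(y_v) < c$. For $w < v$, we have $|y_v - x| = r_v = o(s_w)$, so $g_w(y_v) \geq 2c$. Therefore, $\beta_v(y_v) = 1$. Since every $\beta_v$ vanishes on $\Gamma$, the probability that $\min_v g_v(y_v) \geq c$ is at least
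\[\gamma - \sum_v \langle 1_\Gamma, S_{r_v} \beta_v \rangle = \gamma - \sum_v \langle S_{r_v} 1_\Gamma - 1_\Gamma, \beta_v \rangle.\]
Let $\Xi_v = e^{(4^v + 1)L}$ for $0 \leq v \leq m$. In the $v$th term on the right, frequencies $|\xi| \leq \Xi_{v-1}$ contribute $o(1)$ because $r_v \Xi_{v-1} \to 0$, while frequencies $|\xi| > \Xi_v$ contribute $o(1)$ because $s_v \Xi_v \to \infty$. The remaining ranges $\Xi_{v-1} < |\xi| \leq \Xi_v$ are disjoint and exclude $\xi = 0$. We also have $|\Omega_n - 1| \leq 1.01$ and $\sum_v \beta_v^2 \leq 1 - 1_\Gamma$. By the Cauchy--Schwarz inequality, our probability is at least
\[\gamma - 1.01 \sqrt{\gamma(1-\gamma)} \sqrt{1-\gamma} - o(1) = \sqrt{\gamma}\big(\sqrt{\gamma} - 1.01(1-\gamma)\big) - o(1).\]
For $\gamma \geq 0.39$, this is at least $0.005 - o(1)$, which suffices.
\end{proof}

\subsection{Simultaneous steps are rare}

Recall that $D^v_s = d(M^v_s, M^v_{s+1})$.

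\begin{claim} \label{cl:conflict}
$\sum_{v<w} \sum_s \Ex[D^v_s D^w_s] \leq C + o(1)$.
\end{claim}

\begin{proof}
Let $\tilde D^v_s = d(H^v_s, H^v_{s+1})$. By Claim~\ref{cl:approx}, $\Ex|D^v_s - \tilde D^v_s| = o(1)$. Since $m$ and $J$ are fixed, we may pass freely between the two.

We first consider the light steps. Let $\mu^v_s = \Ex[D^v_s \mid x, u]$. With $\bar\kappa_J = 1$, we have
\[(\mu^v_s)^2 \leq \Ex[(M^v_{s+1} - M^v_s)^2 \mid x,u] = \sum_l \|(F^v_x)_l\|_2^2 \big(\bar\kappa_{s+1}(l)^2 - \bar\kappa_s(l)^2\big).\]
By~\eqref{eq:kbar}, the last bracket is uniformly $o(1)$ for $l < e^{k_s L}$ and for $l \geq e^{(k_{s+1}+1)L}$. Hence,~\eqref{eq:light} gives $\mu^v_s \leq \sqrt{\eta} + o(1)$ whenever $s$ is light. Given $x$ and $u$, the variable $\tilde D^v_s$ is a function of $U\theta_v$, so Lemma~\ref{lem:pair} applies. As $\sum_s \mu^v_s \leq 2$ by Lemma~\ref{lem:energy}, the contribution of the light steps for a given pair $v < w$ is at most
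\[\Ex \sum_{s \text{ light}} \Big( C' \mu^v_s \mu^w_s + \frac{\mu^v_s + \mu^w_s}{2m^2} \Big) + o(1) \leq 2C'\sqrt{\eta} + \frac{2}{m^2} + o(1) \leq \frac{4}{m^2} + o(1).\]
Their total contribution is therefore at most $2 + o(1)$.

For the short steps, given $z, z' \in [1/3, 2/3]$, let
\[e_i^{z,z'} = d\big(P_{(i+z)L} f, P_{(i+1+z')L} f\big).\]
Applying Lemma~\ref{lem:rota} to the even and odd $i$ separately gives $\|\sum_i e_i^{z,z'}\|_2^2 \leq 40$. If $s$ is short and $k_s = k$, then $\tilde D^v_s = e_{k+4^v}^{u_k, u_{k+1}}(y_v)$. All terms being non-negative, we may bound the sum over short steps by the sum over all $k \geq 0$. This removes the dependence of the steps on $x$. Now $y_v$ is uniform in $\TT$, the difference $y_w - y_v$ is independent of $y_v$ and uniform on the sphere of radius $r_{vw} = |r_v\theta_v - r_w\theta_w|$ and both are independent of $u$. The short steps therefore contribute at most
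\[\Ex_{z,z'} \sum_{v<w} \sum_{k \geq 0} \big\langle e^{z,z'}_{k+4^v}, S_{r_{vw}} e^{z,z'}_{k+4^w} \big\rangle + o(1),\]
where $z$ and $z'$ are independent and uniform in $[1/3,2/3]$. Since $r_{vw}/r_v \to 1$ and $\Omega_n$ is continuous and vanishes at infinity, $S_{r_{vw}} - S_{r_v}$ has operator norm $o(1)$. As $\sum_i \|e_i^{z,z'}\|_2^2 \leq 40$, we may replace $r_{vw}$ by $r_v$ at a cost of $o(1)$. Lemma~\ref{lem:riesz} then bounds the result by $40C_0 + o(1)$.
\end{proof}

\subsection{Passing to the limit}

Let $Y_j = (Y^1_j, \dots, Y^m_j)$ list the states of our martingales at time $j$ and let $\pi_j$ be the conditional law of $Y_{j+1}$ given $\cF_j$. Given $x$ and $u$, the sequence $(U_i\theta_v)_i$ is a Markov chain with transition operators $Q_{\rho_i}$. Hence, $Y^v_{j+1}$ is a function of $x$, $\tau_{j+1}, \dots, \tau_{J-1}$ and $U_j B_j \theta_v$ alone. Conditioning on $x$ and these later times and applying Lemma~\ref{lem:indep}, we see that
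\begin{equation} \label{eq:kwise}
\Ex \Big| \int \prod_{v \in S} g_v \, d\pi_j - \prod_{v \in S} \int g_v \, d\pi_j \Big| = o(1)
\end{equation}
whenever $|S| \leq K$ and each $g_v$ is a fixed continuous function of the $v$th state.

The variables $Y_j$ and $\pi_j$ take values in compact metric spaces which do not depend on $L$, namely, cubes and spaces of probability measures on cubes. We may therefore pass to a subsequence along which they converge jointly in law. Use the same letters for the limit and let $\cF_j$ now be generated by the $Y_i$ and $\pi_i$ with $i \leq j$. For continuous $\phi$ and $g$, the identity
\[\Ex\Big[\phi(Y_0, \pi_0, \dots, Y_j, \pi_j) \Big(g(Y_{j+1}) - \int g \, d\pi_j\Big)\Big] = 0\]
survives in the limit, so $\pi_j$ is still the conditional law of $Y_{j+1}$ given $\cF_j$. Before taking the limit, the means under $\pi_j$ of $M^v_{j+1}$, of $d(M^v_j, M^v_{j+1})$ and of $a^v_{j+1,s}$ for $s > j$ are $M^v_j$, $a^v_{j,j}$ and $a^v_{j,s}$, respectively. These are closed conditions on $(Y_j, \pi_j)$, so they also survive. Thus, the limiting $M^v$ are martingales with states $Y^v_j$.

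These martingales satisfy hypothesis (i) of Lemma~\ref{lem:steer}, by~\eqref{eq:kwise} applied to a countable dense family of functions. They satisfy (ii), by Claims~\ref{cl:approx} and~\ref{cl:start}, since that event is closed. They satisfy (iii), by Claim~\ref{cl:conflict}. We conclude that $\min_v M^v_J > 0$ with positive probability. However,~\eqref{eq:nocopy} says that $\min_v M^v_J = 0$ for every $L$ in our sequence, so the same holds almost surely in the limit. This contradiction completes the proof. \qed

\section{Concluding remarks}

There is a model of ZF with dependent choice in which every subset of $\EE^n$ is measurable, provided an inaccessible cardinal is consistent~\cite{Sol}. Theorem~\ref{thm:col} therefore shows that a positive answer to the question of Erd\H{o}s et al.\ would have to make essential use of the axiom of choice. We think it more likely that measurability is irrelevant.

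\begin{conjecture} \label{conj:all}
There is a natural number $n$ such that $\EE^n \rightarrow (X,X)$ for arbitrarily large finite sets $X \subset \EE^n$.
\end{conjecture}

For unit distances, Davies~\cite{Dav} has shown that measurable and arbitrary colourings need the same number of colours in every dimension $n \geq 4$. His argument transfers inequalities between pair correlations, which does not appear to be enough for Conjecture~\ref{conj:all}. The difficulty for our method is that, in an arbitrary colouring, the colours of all $m$ points may remain undecided until the very last rotation, so that there is no analogue of Claim~\ref{cl:conflict}.

We have not tried to estimate $n_0$ and our use of compactness gives no bound for $\epsilon$. It would be interesting to know whether Theorem~\ref{thm:col} holds with three colours or in the plane. The planar case seems to need a new idea, since there a rotation about $x$ cannot move one point without moving all the others. In this respect, it resembles the Erd\H{o}s similarity problem on the line, where the case of geometric sequences was settled only recently~\cite{OAI2}.

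\end{document}
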